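\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}

\title[Soliton resolution outside a ball]{Soliton resolution for the radial focusing wave equation outside a ball: all dimensions, critical and supercritical powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study radial solutions of the focusing wave equation outside a ball of $\R^d$, $d\geq3$, with Dirichlet boundary condition and any real power $p\geq\frac{d+2}{d-2}$. Without assuming an a priori bound, we prove that every global solution decomposes, continuously in time, into a free wave and either a stationary solution (supercritical powers) or finitely many expanding ground states (critical power). In dimension three, we also find the exact rate of convergence to a nonzero stationary solution for compactly supported data.
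\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq 3$, $\Omega=\{x\in\R^d:|x|>1\}$, and let $\HHH$ be the space of real radial pairs in $\dot H^1_0(\Omega)\times L^2(\Omega)$. This article concerns the problem
\begin{equation}\label{NLW}
\begin{cases}
\partial_t^2u-\Delta u=|u|^{p-1}u,\quad x\in\Omega,\\
(u,\partial_tu)|_{t=0}=(u_0,u_1)\in\HHH,\quad u|_{\partial\Omega}=0.
\end{cases}
\end{equation}
Its conserved energy
$$E(\vec u)=\int_\Omega\Big(\frac12|\nabla u|^2+\frac12(\partial_tu)^2-\frac{|u|^{p+1}}{p+1}\Big)dx$$
is finite on the whole of $\HHH$ if and only if
$$p\geq p_*:=\frac{d+2}{d-2}.$$
We assume this throughout; $p$ need not be an integer. Some solutions blow up in finite time. The soliton resolution conjecture predicts that the others split into coherent structures and a \emph{free wave}, that is, a solution in $\HHH$ of the linear Dirichlet problem. The closest earlier results are the following.
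\begin{itemize}
\item For $d=3$ and odd integers $p\geq7$, Duyckaerts and Yang \cite{DY21} proved that a global solution of \eqref{NLW} is asymptotically a stationary solution plus a free wave. They constructed the associated center-stable manifolds in \cite{DY24}. Bizo\'n and Maliborski \cite{BM} studied the threshold for blow-up in odd dimensions, partly by numerical methods.
\item For equivariant wave maps outside a ball of $\R^3$, soliton resolution is proved in \cite{KLS,KLLS}. There the energy is coercive, and the problem reduces to a wave equation in odd dimension.
\item Without obstacle and for $p=p_*$, radial soliton resolution is due to Duyckaerts, Kenig and Merle in odd dimensions \cite{DKM13,DKM23}, to the same authors with Martel for $d=4$ \cite{DKMM} and with Collot for $d=6$ \cite{CDKM6}, and to Jendrej and Lawrie for all $d\geq4$ \cite{JL}. The theorems of \cite{DKM23,JL} assume that the solution is bounded in the energy space.
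\end{itemize}

We treat \eqref{NLW} in every dimension $d\geq3$ and for every $p\geq p_*$. The two regimes differ already at the stationary level.

\begin{proposition}\label{P:stat}
If $p>p_*$, the set of stationary solutions of \eqref{NLW} is countable. If $p=p_*$, it is $\{0\}$.
\end{proposition}

This is elementary, and more precise descriptions are given in \cite{DY21,BM} for the powers considered there. At the critical power, the coherent structures are instead the ground states of the equation on $\R^d$,
$$W_\lambda(x)=\lambda^{-\frac{d-2}2}W(x/\lambda),\qquad W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}{2}}.$$

\begin{theorem}\label{T:main}
Let $d\geq3$, $p\geq p_*$, and let $u$ be a solution of \eqref{NLW} defined for all $t\geq0$. Then $\sup_{t\geq0}\|\vec u(t)\|_\HHH<\infty$, and there is a free wave $u_L$ with the following property.
\begin{enumerate}
\item[(a)] If $p>p_*$, there is a stationary solution $Q$ of \eqref{NLW} such that
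$$\lim_{t\to\infty}\|\vec u(t)-\vec u_L(t)-(Q,0)\|_\HHH=0.$$
\item[(b)] If $p=p_*$, there are an integer $J\geq0$, signs $\iota_j$ and continuous functions $\lambda_j$, defined for large $t$, such that $1\ll\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll t$ and
$$\lim_{t\to\infty}\Big\|\vec u(t)-\vec u_L(t)-\sum_{j=1}^J\iota_j(W_{\lambda_j(t)},0)\Big\|_{\dot H^1(\Omega)\times L^2(\Omega)}=0.$$
\end{enumerate}
\end{theorem}

We say that $u$ \emph{scatters} if it is global and $Q=0$ or $J=0$. The other alternative does occur.

\begin{corollary}\label{C:threshold}
Let $(u_0,u_1)\in\HHH$ with $u_0\neq0$. For some $\alpha>0$, the solution with data $\alpha(u_0,u_1)$ is global for positive times and does not scatter.
\end{corollary}

In particular, conclusion (a) is false at $p=p_*$, even for smooth compactly supported data.

The exact rate of the local convergence to a nonzero $Q$ was left as a question in \cite{DY21}. We answer it for compactly supported data.

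\begin{theorem}\label{T:rate}
Let $d=3$, $p>5$, and let $u$ be a global solution with compactly supported data for which $Q\neq0$. Let $\ell=\lim_{r\to\infty}rQ(r)$, which is nonzero, and let $\Phi$ be the radial solution of
$$\Delta\Phi+p|Q|^{p-1}\Phi=0,\qquad\Phi(1)=0,\quad\Phi(\infty)=1.$$
Then, uniformly for bounded $r$,
$$\lim_{t\to\infty}t^{p-2}\big(u-Q,\ \partial_r(u-Q),\ \partial_tu\big)=-\frac{2^{p-2}}{p-2}\,|\ell|^{p-1}\ell\;\big(\Phi,\Phi',0\big).$$
\end{theorem}

The leading term thus depends on the data only through $Q$. The exponent $p-2$ is the one predicted, and tested numerically near the ground state, in \cite{BM}. We make no claim about nonradial solutions, about $p<p_*$, or about which integers $J$ occur in (b).

As in \cite{DKM13,DY21}, the heart of the proof is that solutions which emit no radiation are stationary (Proposition \ref{P:rigidity}). In high dimensions this is obstructed by nonradiative linear waves that are polynomial in time and, when $d$ is even, by a resonance \cite{KLLS,CDKM}. We use neither exterior energy lower bounds nor modulation theory. Instead, we rescale at spatial infinity and apply a Liouville theorem. At the critical power, the resonance is then excluded by the focusing sign, and the other polynomial waves by a monotonicity formula whose vertex is sent to infinity.

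Several ingredients are borrowed. The concavity argument is Levine's \cite{Le}, used as in \cite{DKM13,DY21}. Radiation fields are obtained along characteristics, as in Shen \cite{Sh}. The multiplier in our monotonicity formula is familiar from \cite{MZ,ST,DJKM}. The remainder is removed by virial identities, following Jia and Kenig \cite{JK}. Scales are chosen by the classical device of P\'olya peaks, and by a doubling argument in the spirit of \cite{PQS}.

Section \ref{S:prelim} collects preliminary estimates. Theorem \ref{T:main} is proved in Section \ref{S:class}, and Corollary \ref{C:threshold} and Theorem \ref{T:rate} in Section \ref{S:further}.

\subsection*{Notations}
We write $r=|x|$ and $\vec f=(f,\partial_tf)$, and omit the area of the unit sphere from radial integrals. The relation $f\lesssim g$ means $f\leq Cg$, and $f\approx g$ means $f\lesssim g\lesssim f$. For functions of time, $f\ll g$ means $f/g\to0$ as $t\to\infty$. We fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$.

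\section{Preliminaries}\label{S:prelim}

\subsection{Change of unknown and Cauchy theory}
Put
$$\nu=\frac{d-2}2,\qquad\kappa=\nu^2-\frac14,\qquad\delta=\nu(p-1)-2,\qquad\sigma=\frac{2\delta}{p-1}.$$
Thus $\delta\geq0$, with equality exactly when $p=p_*$. We always associate to $u$ the functions
$$v=r^\nu u,\quad w=r^{1/2}v,\quad q=r^{-\delta}|v|^{p-1},\quad a=w_t+w_r,\quad b=w_t-w_r.$$
The equation takes the two equivalent forms
\begin{equation}\label{eqv}
v_{tt}-v_{rr}-\frac{v_r}r=\frac{q-\nu^2}{r^2}v,\qquad w_{tt}-w_{rr}=F:=\frac{q-\kappa}{r^2}w.
\end{equation}
In particular $(\partial_t-\partial_r)a=(\partial_t+\partial_r)b=F$. The \emph{free equation} is \eqref{eqv} with $q$ replaced by $0$. The scaling
\begin{equation}\label{scaling}
v\longmapsto\mu^{-\sigma/2}v(t_0+\mu t,\mu r),\qquad\mu\geq1,
\end{equation}
preserves \eqref{eqv} and the values of $q$, and multiplies the energy by $\mu^{-\sigma}$. It moves the boundary to $r_0=1/\mu$. Such rescalings of solutions of \eqref{NLW} will be called \emph{Dirichlet solutions}.

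For an interval $I$ let
$$\|\vec v\|_I^2=\int_I\Big(v_t^2+v_r^2+\frac{\nu^2v^2}{r^2}\Big)r\,dr.$$
We omit $I$ when it is the whole spatial domain; then $\|\vec v\|=\|\vec u\|_\HHH$ for solutions of \eqref{NLW}. If $I=[r_1,r_2]$, and either $r_2\geq2r_1$ or $v(r_1)=0$, then
\begin{equation}\label{Sob}
\sup_I|v|\lesssim\|\vec v\|_I.
\end{equation}
Radial functions in $\dot H^1_0(\Omega)$ therefore belong to $L^{2d/(d-2)}\cap L^\infty\subset L^{2p}$, and the nonlinearity is Lipschitz from bounded sets of such functions into $L^2$. By the energy inequality and the contraction principle, \eqref{NLW} is locally well-posed in $\HHH$, with an existence time depending only on the norm of the data. Since $\||u|^{p-1}u\|_{L^2}\lesssim(\sup q)\|\vec u\|_\HHH$, a solution can be continued as long as $v$ stays bounded.

We use the densities
\begin{gather*}
U=\Big(\frac{\nu^2}2-\frac q{p+1}\Big)v^2,\qquad e=\frac{v_t^2+v_r^2}2+\frac U{r^2},\qquad\Pi=\frac{r^2(v_t^2+v_r^2)}2-U,\\
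\LLL=v_t^2-v_r^2+\frac{(q-\nu^2)v^2}{r^2},\qquad g=v_t^2+v_r^2+\frac{(q+\nu^2)v^2}{r^2}.
\end{gather*}
Then $E=\int e\,r\,dr$, and
\begin{align}
\partial_t(re)&=\partial_r(rv_tv_r),\label{idE}\\
\partial_t(r^2v_tv_r)&=\partial_r\Pi-rv_t^2+\frac{\delta\,qv^2}{(p+1)r},\label{idP}\\
\Box(v^2)&=2\LLL,\qquad\text{where }\Box=\partial_t^2-\partial_r^2-r^{-1}\partial_r.\label{idL}
\end{align}
The integrated forms of these identities extend to finite energy solutions by approximation. The only boundary term that we shall meet is $\Pi|_{r=r_0}\geq0$, and it will have a favourable sign.

\subsection{Radial free waves}
\begin{lemma}\label{L:free}
For every $G\in L^2(\R)$ there is a free wave $u_L$ such that $\|\vec v_L\|^2=\frac12\|G\|_{L^2}^2$ and, as $t\to\infty$,
$$\|a_L(t)\|_{L^2(dr)}+\|b_L(t)-G(t-\cdot)\|_{L^2(dr)}+\|w_L(t)/r\|_{L^2(dr)}+\|v_L(t)\|_{L^\infty}\to0.$$
\end{lemma}
\begin{proof}
Suppose first that $G=2\Psi'$ with $\Psi\in C_c^\infty(\R)$. For large $t$, the function $w=\Psi(t-r)$ satisfies the boundary condition, and solves the free equation up to an error of size $O(t^{-2})$ in $L^2(dr)$. Duhamel's formula from $t=\infty$ gives a free wave asymptotic to it in the energy norm, which has the stated properties. Such $G$ are dense in $L^2$, and the general case follows from conservation of the norm and \eqref{Sob}.
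\end{proof}

\subsection{Exterior and pointwise estimates}
\begin{lemma}\label{L:ext}
Let $v$ solve \eqref{eqv} in $\{r\geq R+|t-t_0|\}$, for $t$ in an interval containing $t_0$. If $q\leq\nu^2$ in this region, then
$$\|\vec v(t)\|_{(R+|t-t_0|,\infty)}\lesssim\|\vec v(t_0)\|_{(R,\infty)}.$$
There is $\eps_0>0$ such that the condition on $q$ holds automatically if $R\geq1$ and $\|\vec v(t_0)\|_{(R,\infty)}\leq\eps_0$.
\end{lemma}
\begin{proof}
Where $q\leq\nu^2$ we have $e\approx g$ and $e\geq|v_tv_r|$. By \eqref{idE}, the energy in $[R+|t-t_0|,R'-|t-t_0|]$ is nonincreasing in $|t-t_0|$. Let $R'\to\infty$. The last assertion follows from \eqref{Sob} and a continuity argument in these trapezoids.
\end{proof}

Since the equation is one-dimensional, bounds on average in time give pointwise bounds.
\begin{lemma}\label{L:point}
Let $v$ be a Dirichlet solution on $[t-\rho,t]$, and $0<\rho\leq r/2$. If $\int_{t-\rho}^t\int g\,r'dr'dt'\leq M\rho$, then $|v(t,r)|\lesssim(1+M)(1+r^{-\delta})$.
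\end{lemma}
\begin{proof}
Choose $t_1\in[t-\rho,t]$ with $\|\vec v(t_1)\|^2\leq M$. Extend $w$ oddly across the boundary, and express $w(t,r)$ by d'Alembert's formula from time $t_1$. Only radii in $[r/2,3r/2]$ are involved. The data contribute $O(\sqrt{Mr})$. From $q|v|\leq qv^2+r^{-\delta}$ we get $|F|\lesssim r^{-3/2}(1+r^{-\delta}+r^2g)$, so the source contributes $O\big(r^{1/2}(1+r^{-\delta}+M)\big)$.
\end{proof}

\begin{lemma}\label{L:cone}
Let $v$ solve \eqref{eqv} in $\{t\geq0,\ r\geq2\}$, with $|v|\lesssim1+t/r$. Assume that $\sup_{r\geq L+t}|v|\to0$ as $L\to\infty$, and that for some $G\in L^2(\R)$,
\begin{equation}\label{rayb}
b(t,r)=G(t-r)-\int_0^\infty F(t+\tau,r+\tau)\,d\tau.
\end{equation}
Then for every finite $A$, $\sup_{0\leq t\leq Ar}|v(t,r)|\to0$ as $r\to\infty$.
\end{lemma}
\begin{proof}
For $-L\leq s\leq AL$ let $M(s)$ be the supremum of $|v|$ on the set $\{t\geq0,\ r\geq L,\ t-r\leq s\}$. On this set $|F|\leq C_A|v|r^{-3/2}$, so that
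$$|b(t,r)|\leq|G(t-r)|+C_Ar^{-1/2}M(t-r)\quad\text{if }t-r\geq-L.$$
Integrate $b$ along the ray $(t-\tau,r+\tau)$ until it meets the line $t-r=-L$. This happens at a nonnegative time and at a radius at most $C_Ar$. We obtain
$$M(s)\leq C_A\Big(M(-L)+L^{-1/2}\int_{-L}^{AL}|G|+L^{-1}\int_{-L}^sM\Big).$$
The first two terms tend to $0$ as $L\to\infty$. By Gr\"onwall's lemma $M(AL)\to0$, which gives the result with $L=r$.
\end{proof}

\subsection{Stationary solutions}
When $p=p_*$ we have $r^\nu W_\lambda(r)=\omega(\log(r/\lambda)-x_0)$, where $x_0$ is a constant and
$$\omega(x)=\omega_0\sech^\nu x,\qquad\omega_0^{p-1}=\tfrac{p+1}2\nu^2.$$

\begin{lemma}\label{L:stat}
Let $v\neq0$ be a stationary solution of \eqref{eqv} on $(0,\infty)$ with $\int_0^\infty g\,r\,dr<\infty$. Then $p=p_*$ and $v=\pm r^\nu W_\lambda$ for some $\lambda>0$.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{L:stat} and Proposition \ref{P:stat}]
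In the variable $x=\log r$, the stationary equation is $v''=(\nu^2-q)v$, and $\Pi=\frac12v'^2-U$ satisfies $\Pi'=-\delta qv^2/(p+1)$. In the lemma, $\Pi$ is monotone and integrable on $\R$, hence zero. This forces $\delta=0$, and $v$ is a translate of $\pm\omega$. In the same way, if $\delta=0$ a stationary solution of \eqref{NLW} has $\Pi=0$. Then $v=v'=0$ on the boundary, and $v=0$.

Let $\delta>0$, and let $v$ be a stationary solution of \eqref{NLW}. It is bounded, so $q$ is integrable at $x=+\infty$. By the asymptotic theory of linear differential equations, $v=(\ell+o(1))e^{-\nu x}$, with $\ell\neq0$ unless $v=0$. The same fact applied to differences shows that $\ell$ determines $v$. The scaling \eqref{scaling} multiplies $\ell$ by $\mu^{-\nu-\sigma/2}$. Hence every $v\neq0$ is, up to sign, a rescaling of one fixed maximal solution of the differential equation. The boundary condition requires $\log\mu$ to be a zero of that solution, and these zeros are isolated.
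\end{proof}

Note that a nonzero stationary solution satisfies $q\geq\nu^2$ at a maximum point of $|v|$.

\subsection{Nonradiative solutions of linear equations}
For $1<A\leq\infty$ and $R>0$ let $\Gamma_{A,R}=\{r\geq R,\ |t|\leq Ar\}$. A function $z\in C^1(\Gamma_{A,R})$ is \emph{nonradiative for the potential $V$} if
\begin{equation}\label{nonrad}
(z_t\pm z_r)(t,r)=\pm\int_0^\infty(Vz)(t\mp\tau,r+\tau)\,d\tau.
\end{equation}
It then solves $z_{tt}-z_{rr}=Vz$. Put $Z(r)=\sup_{|t|\leq Ar}|z(t,r)|$, which we assume to be locally bounded. If $|V|\lesssim r^{-2}$, then
\begin{equation}\label{grad}
|z_t|+|z_r|\lesssim\int_r^\infty Z(s)s^{-2}ds.
\end{equation}

For integers $0\leq k\leq\nu$, the free equation for $v$ has the solution
$$\phi_k=r^{-\nu}\sum_{0\leq2j\leq k}c_jt^{k-2j}r^{2j},$$
where $c_0=1$ and $(2j+2)(2j+2-2\nu)c_{j+1}=(k-2j)(k-2j-1)c_j$. It is homogeneous of degree $k-\nu$. If $\nu$ is an integer, $\phi_\nu$ is a multiple of $T_\nu(t/r)$, where $T_\nu$ is the Chebyshev polynomial. This is the resonance.

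\begin{lemma}\label{L:Liouville}
\begin{enumerate}
\item[(i)] Let $z$ be nonradiative in $\Gamma_{A,R}$, with $r^2V$ bounded and $r^2|V|\leq\kappa+o(1)$ uniformly as $r\to\infty$. If $Z(r)\lesssim r^{-\gamma}$ with $\gamma>\nu-\frac12$, then $z=0$.
\item[(ii)] Let $z$ be nonradiative for $V=-\kappa/r^2$ in $\Gamma_{A,R}$ for all $R>0$. Assume $r^{-1/2}Z(r)\lesssim\max(r^{-\alpha},r^{-\beta})$ with $-\frac12<\beta<\alpha$. Then $r^{-1/2}z$ is a linear combination of those $\phi_k$ for which $\beta\leq\nu-k\leq\alpha$. If $A=\infty$, only $k=0$ can occur.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Integrating from infinity the expression of $z_r$ given by \eqref{nonrad}, we get
$$Z(r)\leq\int_r^\infty(s-r)\,Z(s)\sup_t|V(t,s)|\,ds.$$
Hence $S=\sup_{r\geq R'}r^\gamma Z$ satisfies $S\leq\frac{\kappa+o(1)}{\gamma(\gamma+1)}S$ as $R'\to\infty$. Since $\gamma(\gamma+1)>\kappa$, the function $Z$ vanishes for large $r$. By Gr\"onwall's lemma it vanishes for all $r\geq R$.

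(ii) By \eqref{grad} we may differentiate \eqref{nonrad} in $t$. So $z_t$ is nonradiative, and decays faster than $z$ by one power of $r$. Iterating and using (i), we find that $r^{-1/2}z=\sum_{j\leq k}f_j(r)t^j$ with $f_j=O(r^{-\beta-j})$ at infinity. If $A=\infty$, boundedness in $t$ gives $k=0$. The top coefficient, if nonzero, is a combination of $r^{\pm\nu}$. The bound forces $f_k=cr^{-\nu}$ and $k\leq\nu-\beta$, hence $k\leq\nu$ because $2\nu$ is an integer. Subtract $c\phi_k$ and repeat. The restriction on the degrees follows by letting $r\to0$ and $r\to\infty$.
\end{proof}

\section{Classification of global solutions}\label{S:class}

\subsection{Rigidity}
\begin{proposition}\label{P:rigidity}
Let $v_n$ be Dirichlet solutions on $[-T_n,T_n]\times[r_n,\infty)$, with $T_n\to\infty$ and $r_n\to r_*\in[0,1]$, such that
\begin{equation}\label{window}
\sup_{t_0\in\R}\ \limsup_{n\to\infty}\int_{t_0}^{t_0+1}\int g_n\,r\,dr\,dt<\infty.
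\end{equation}
Assume that $\|\vec v_n(t)-\vec v(t)\|_I\to0$, locally uniformly in $t$, for every compact $I\subset(r_*,\infty)$. Assume also that, in $\Gamma_{\infty,R}$ for every $R>r_*$, the limit $v$ is bounded and $w$ is nonradiative for the potential $(q-\kappa)/r^2$. Then $v$ is stationary.
\end{proposition}
\begin{proof}
\emph{Step 1. Rescaling at infinity.} By \eqref{grad}, $|w_t|+|w_r|\lesssim r^{-1/2}$. We may therefore differentiate \eqref{nonrad}: $w$ is $C^2$, and $w_t$ is nonradiative for the potential $(pq-\kappa)/r^2$. For $4\leq A\leq\infty$ define the continuous function $h$ and the function $m$ by
$$h(r)=\sup_{|t|\leq Ar}|v|,\qquad m(r)=\sup_{|t|\leq Ar}\big(|v|+r|v_t|+r|v_r|\big).$$
By \eqref{grad}, for $r\geq2$,
\begin{equation}\label{mh}
m(r)\lesssim h(r)+r^{1/2}\int_r^\infty h(s)s^{-3/2}ds.
\end{equation}
Suppose that $\sup_{|t|\leq Ar}q\to0$ as $r\to\infty$. We record two facts.

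First, Lemma \ref{L:Liouville}(i), applied to $w_t$ with $\gamma=\nu+\frac14$, gives
\begin{equation}\label{criterion}
h(r)\lesssim r^{\frac14-\nu}\ \text{ for }r\geq 2\quad\Longrightarrow\quad v_t=0\ \text{ for }r>r_*,\ |t|\leq Ar.
\end{equation}

Second, let $\tilde h\gtrsim h$ be continuous and $-\frac12<\beta<\alpha$. Suppose that $r^\beta\tilde h\to0$ and that $r^\alpha\tilde h$ is unbounded at infinity. Put $\vartheta(r)=\min(r^\alpha,r^\beta)$, and let $L_j$ maximize $\tilde h(r)\vartheta(r/j)$ over $r\geq2$. Since $\vartheta(xy)\geq\vartheta(x)\vartheta(y)$,
\begin{equation}\label{peak}
\tilde h(r)\leq\tilde h(L_j)\max\big((L_j/r)^\alpha,(L_j/r)^\beta\big)\qquad(r\geq2).
\end{equation}
Moreover $L_j^\alpha\tilde h(L_j)\geq\sup_{2\leq r\leq j}r^\alpha\tilde h(r)\to\infty$, so $L_j\to\infty$. By \eqref{mh} and \eqref{peak}, a subsequence of
$$\tilde v_j(t,r)=v(L_jt,L_jr)/\tilde h(L_j)$$
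converges locally uniformly in $\{r>0,\ |t|\leq Ar\}$. By dominated convergence in \eqref{nonrad}, the convergence holds locally in $C^1$, and the limit $\tilde v$ is of the form given by Lemma \ref{L:Liouville}(ii). If $\tilde h=h$, then $\tilde v\neq0$. When $A=\infty$, this last point requires translating each $\tilde v_j$ in time so that $|\tilde v_j(0,1)|\geq\frac12$.

\emph{Step 2. Supercritical powers.} If $\delta>0$, then $q\lesssim r^{-\delta}$, and we take $A=\infty$, $\tilde h=h$, $\beta=-\frac14$, $\alpha=\nu-\frac14$. No $\phi_k$ is admissible for $\tilde v$. Hence $r^\alpha h$ is bounded, and \eqref{criterion} concludes the proof. From now on $\delta=0$.

\emph{Step 3. Polynomial decay.} Translating each $v_n$ by a time in $[0,1]$ and extracting a subsequence, we may assume that $\int g_n(0)\,r\,dr$ is bounded. Then $\vec v(0)$ has finite norm. Lemmas \ref{L:ext} and \ref{L:cone} (with $G=0$), in both time directions, and \eqref{mh} give
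\begin{equation}\label{mzero}
\lim_{r\to\infty}m(r)=0\quad\text{for every finite }A.
\end{equation}
We claim that $h(r)\lesssim r^{-1/4}$ for every finite $A$. Assume the contrary, and take $\alpha=\frac14$, $\beta=0$. If $\nu$ is not an integer, no $\phi_k$ is admissible, and Step 1 with $\tilde h=h$ gives a contradiction.

Let $\nu$ be an integer. We measure the resonant component of $v$ by
$$c(r)=-\frac r{\nu\pi}\int_0^\pi\big(v_r-\cos\varphi\,v_t\big)(r\cos\varphi,r)\,\cos(\nu\varphi)\,d\varphi.$$
For $v=T_\nu(t/r)$ this equals $\frac1\pi\int_0^\pi\frac{\cos\varphi\sin2\nu\varphi}{\sin\varphi}d\varphi=1$. In general, at the point $(r\cos\varphi,r)$,
$$\frac d{dr}\big[r(v_r-\cos\varphi\,v_t)\big]=-r\,\Box v+\frac1r\,\partial_\varphi^2\big[v(r\cos\varphi,r)\big].$$
Two integrations by parts in $\varphi$, which produce no boundary terms, give
\begin{equation}\label{cprime}
rc'(r)=\frac1{\nu\pi}\int_0^\pi\big(|v|^{p-1}v\big)(r\cos\varphi,r)\cos(\nu\varphi)\,d\varphi.
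\end{equation}
Apply Step 1 with $\tilde h=\max\big(|c|,\,h/(2T_\nu(A))\big)$, which tends to $0$ by \eqref{mzero}. The limit is $\tilde v=\gamma T_\nu(t/r)$ for some $\gamma\in\R$. Thus
$$\frac{c(L_j)}{\tilde h(L_j)}\to\gamma,\qquad\frac{h(L_j)}{2T_\nu(A)\tilde h(L_j)}\to\frac{|\gamma|}2.$$
It follows that $|\gamma|=1$ and that $\tilde h(L_j)=|c(L_j)|$ for large $j$. By \eqref{peak}, $|c(r)|\leq|c(L_j)|$ for $r\geq L_j$, so $(cc')(L_j)\leq0$. But \eqref{cprime} gives
$$\frac{L_j\,(cc')(L_j)}{\tilde h(L_j)^{p+1}}\longrightarrow\frac1{\nu\pi}\int_0^\pi|\cos\nu\varphi|^{p+1}d\varphi>0.$$
This contradiction proves the claim. If $d=3$, then $\nu=\frac12$, and \eqref{criterion} concludes the proof since $A$ is arbitrary. We now assume $\nu\geq1$ and fix $A=4$.

\emph{Step 4. A monotonicity formula.} We prove that for $L\geq8$,
\begin{equation}\label{mono}
\iint_{|t|\leq L,\ r_*<r\leq L/4}\Big(v_t+\frac{\sgn(t)\,r}{|t|+L}v_r\Big)^2r\,dr\,dt\lesssim\Theta(L),
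\end{equation}
where
$$\Theta(L)=\frac1L+\frac1L\int_2^Lm^2\,r\,dr+L\int_{L/4}^\infty m^2\,\frac{dr}r.$$
For $t\geq0$ let $\tau=t+L$ and $\rho=\sqrt{\tau^2-r^2}$, and put
$$X=\Big(\frac\tau\rho-1\Big)re+\frac{r^2}\rho v_tv_r,\qquad Y=\Big(\frac\tau\rho-1\Big)rv_tv_r+\frac\Pi\rho.$$
Multiply \eqref{idE} by $\frac\tau\rho-1$ and \eqref{idP} by $\frac1\rho$. Since $r^2e+\Pi=r^2(v_t^2+v_r^2)$, we find
$$\partial_tX-\partial_rY=-r\,\frac{(\tau v_t+rv_r)^2}{\rho^3}.$$
For $r\leq\tau/2$ we have $|X|+|Y|\lesssim r^2g/\tau$. We apply the identity to $v_n$, and integrate it against $\chi=\chi(r/\tau)$. As $Y\geq0$ on the boundary,
\begin{multline*}
\int_0^{T'}\!\!\int\chi\,\frac{(\tau\partial_tv_n+r\partial_rv_n)^2}{\rho^3}\,r\,dr\,dt\\
\leq\int\chi X_n(0)\,dr-\int\chi X_n(T')\,dr+C\int_0^{T'}\!\!\int_{\tau/4}^{\tau/2}g_n\,r\,dr\,\frac{dt}\tau.
\end{multline*}
Average over $T'\in[T,2T]$, and let $n\to\infty$, then $T\to\infty$. In the term at time $T'$, the region $r\leq\eps T$ contributes $O(\eps)$ by \eqref{window}, and the region $r\geq\eps T$ contributes $o(1)$ by \eqref{mzero}. This term therefore disappears. In the limit, the last term is $O\big(\int_{L/4}^\infty m^2dr/r\big)$.

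Now add the same inequality for $v_n(-t)$. The two terms $r^2\rho^{-1}\partial_tv_n\partial_rv_n$ at $t=0$ cancel. What remains at $t=0$ is at most $CL^{-2}\int_{r\leq L/2}r^3g_n(0)\,dr$, whose upper limit is $O\big(L^{-2}(1+\int_2^Lm^2r\,dr)\big)$. Multiplying by $L$, we obtain \eqref{mono}.

\emph{Step 5. Conclusion.} We claim that $h(r)\lesssim r^{-3/4}$. If not, apply Step 1 with $\tilde h=h$, $\alpha=\frac34$ and $\beta=\frac18$, as Step 3 allows. Then $\tilde v$ is a nonzero multiple of $\phi_k$ with $k=\nu-\frac12$; in particular $k\geq1$. By \eqref{mh}, \eqref{peak} and $L_j^{3/4}h(L_j)\to\infty$, we have $\Theta(L_j)\lesssim L_jh(L_j)^2$. Rescaling \eqref{mono} and using Fatou's lemma, we see that
$$\partial_t\phi_k+\frac{\sgn(t)\,r}{1+|t|}\,\partial_r\phi_k\in L^2\big(\{|t|\leq r\leq\tfrac14\},\,r\,dr\,dt\big).$$
The second term is $O(r^{-1/2})$, hence square integrable. The first is nonzero and homogeneous of degree $-\frac32$, hence is not. This proves the claim.

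Consequently $\Theta(L)\lesssim L^{-1/2}$. Letting $L\to\infty$ in \eqref{mono} gives $v_t=0$.
\end{proof}

In the rest of this section, $u$ is a solution of \eqref{NLW} on $[0,\infty)$.

\subsection{Boundedness on average in time}
\begin{lemma}\label{L:Levine}
Choose $R_0\geq1$ with $\|\vec v(0)\|_{(R_0,\infty)}\leq\eps_0$. There is a constant $C$, depending only on $R_0$ and on a bound for $\|\vec v(0)\|$, such that
$$\int_0^T\!\!\int g\,r\,dr\,dt\leq CT\quad(T>0),\qquad|v(t,r)|\leq C\Big(1+\frac tr\Big).$$
\end{lemma}
\begin{proof}
The second bound follows from the first and Lemma \ref{L:point} with $\rho=\min(t,r/2)$. For the first, the local theory reduces us to $T\geq1$. Let $L=4(R_0+2T)$, $\chi=\chi(r/L)$, and $y(t)=\int\chi v^2\,r\,dr$. By Lemma \ref{L:ext}, $\int_{L/4}^\infty g\,r\,dr\lesssim1$ for $0\leq t\leq2T$. Since
$$\LLL=\frac{p+3}2v_t^2+\frac{p-1}2\Big(v_r^2+\frac{\nu^2v^2}{r^2}\Big)-(p+1)e,$$
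identity \eqref{idL} gives, on $[0,2T]$ and with a constant $B>0$,
\begin{equation}\label{ysecond}
y''\geq(p+3)\int\chi v_t^2\,r\,dr+(p-1)\int\chi\Big(v_r^2+\frac{\nu^2v^2}{r^2}\Big)r\,dr-B.
\end{equation}
By the Cauchy--Schwarz inequality, $yy''\geq(2\gamma-1)y'^2-By$, where $\gamma=\frac{p+7}8>1$.

Suppose that $y'>0$ and $(\gamma-1)y'^2>By$ at some time $t_0\leq T$. As long as these inequalities hold, $yy''\geq\gamma y'^2$ and $y'^2/y$ increases. So they persist on $[t_0,2T]$, where $y^{1-\gamma}$ is then concave and positive. This requires $(\gamma-1)Ty'(t_0)\leq y(t_0)$.

In all cases, therefore, $y'\lesssim\sqrt y+y/T$ on $[0,T]$. As $y(0)\lesssim T^2$ and $|y'(0)|\lesssim T$, we get $y(T)\lesssim T^2$ and $y'(T)\lesssim T$. Integrating \eqref{ysecond} gives $\int_0^T\|\vec v\|^2dt\lesssim T$. The remaining part of $g$ is bounded by conservation of energy.
\end{proof}

\subsection{The radiation term}
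Set $F=0$ for $t<0$ and $H=a(0,\cdot)\in L^2(1,\infty)$. Integration along characteristics gives
\begin{equation}\label{raya}
a(t,r)=H(t+r)+\int_0^\infty F(t-\tau,r+\tau)\,d\tau.
\end{equation}

\begin{proposition}\label{P:rad}
There is $G\in L^2(\R)$ such that \eqref{rayb} holds for $t\geq0$, $r\geq1$. Let $u_L$ be the corresponding free wave. For all finite $A$ and all $\eps\in(0,1)$,
\begin{equation}\label{rad}
\lim_{r\to\infty}\sup_{0\leq t\leq Ar}|v(t,r)|=0,\qquad\lim_{t\to\infty}\|\vec v(t)-\vec v_L(t)\|_{(\eps t,\infty)}=0.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{L:Levine}, $F=O(r^{-3/2})$ on each outgoing ray. Hence $G(s)=\lim_{t\to\infty}b(t,t-s)$ exists for almost every $s$, and \eqref{rayb} holds. The same lemma gives times $t_n\to\infty$ at which $\|\vec v\|$ is bounded, so $G\in L^2$ by Fatou's lemma. Lemmas \ref{L:ext} and \ref{L:cone} give the first limit.

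It follows that, for $r\geq\eps t$ and $t\to\infty$, the integrals in \eqref{rayb} and \eqref{raya} are $o(r^{-1/2})$, as is $w/r$. Their norms in $L^2((\eps t,2t),dr)$ tend to $0$, and so does that of $H(t+\cdot)$. Comparison with Lemma \ref{L:free} gives the second limit on $(\eps t,2t)$. On $(2t,\infty)$ the norms of $\vec v$ and $\vec v_L$ both tend to $0$, by Lemmas \ref{L:ext} and \ref{L:free}.
\end{proof}

\subsection{Limits of rescalings}
If $p>p_*$, we call a point $(t,r)$ \emph{good} when $q(t,r)\leq\nu^2$. If $p=p_*$, we call it good when
$$|v(t,r)|\leq\omega_0+\eta\qquad\text{and}\qquad\min_{[r,Kr]}|v(t,\cdot)|\leq\frac{\omega_0}2.$$
Here $K$ is fixed so that $\omega$ takes a value smaller than $\omega_0/2$ on every closed interval of length $\log K$, and $\eta>0$ is small depending on $K$. Other points are \emph{bad}. These notions are invariant under \eqref{scaling}.

If all the points $(t,r)$ with $r\geq R$ are good, then at time $t$
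\begin{equation}\label{coercive}
\int_R^\infty g\,r\,dr\lesssim\int_R^\infty e\,r\,dr.
\end{equation}
This is clear for $p>p_*$. For $p=p_*$, we have $U=\frac{\nu^2}2v^2\big(1-(|v|/\omega_0)^{p-1}\big)$, and we argue on each interval $I=[K^jR,K^{j+1}R]$. If $|v|\leq\frac34\omega_0$ on $I$, then $e\approx g$ there. Otherwise $\int_Iv_r^2\,r\,dr\geq\omega_0^2/(16\log K)$, while $v$ is bounded and $U\geq-C\eta$. This gives the estimate on $I$ if $\eta$ is small.

\begin{proposition}\label{P:limit}
Let $\mu_n\geq1$ be constant or tend to infinity, let $t_n/\mu_n\to\infty$, and let $0<\eps_n\to0$. Assume that all points with $t\geq0$ and $r\geq2\mu_n+\eps_n|t-t_n|$ are good. Put
$$v_n(t,r)=\mu_n^{-\sigma/2}v(t_n+\mu_nt,\mu_nr).$$
Let $D=[1/\mu_n,\infty)$ if $\mu_n$ is constant, and $D=(0,\infty)$ otherwise. Then there is a stationary solution $S$ of \eqref{eqv} on $D$, with $\int_Dg\,r\,dr<\infty$, such that along a subsequence $\|\vec v_n(0)-(S,0)\|_I\to0$ for every compact $I\subset D$.
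\end{proposition}
\begin{proof}
\emph{Step 1. Proof of \eqref{window}.} Fix $t_0$ and let $\psi=\psi_1(t)\psi_2(r)$. Here $0\leq\psi_1\leq1$ equals $1$ on $[t_0,t_0+1]$ and is supported in $[t_0-1,t_0+2]$, and $\psi_2$ decreases from $1$ on $[0,3]$ to $0$ on $[4,\infty)$. Taking high powers of smooth cut-offs, we arrange that $|\Box\psi|\lesssim\psi^{2/(p+1)}$. All double integrals in this step are taken with respect to $r\,dr\,dt$.

For $\frac1{p+1}<\theta<\frac12$ we have $e+\theta\LLL\gtrsim g$. Hence \eqref{idL} gives, for some $c>0$,
$$2c\iint\psi g_n\leq\iint\psi e_n+C\iint_{\{\psi>0\}}\psi^{\frac2{p+1}}v_n^2.$$
On the support of $\psi$ we have $|v_n|^{p+1}\lesssim g_n$. By Young's inequality,
$$c\iint\psi g_n\leq\iint\psi e_n+C.$$
For large $n$, the points with $r\geq3$ and $\psi_1(t)\neq0$ are good for $v_n$. As $1-\psi_2$ is an average of indicator functions of half-lines, \eqref{coercive} gives, after decreasing $c$,
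$$c\iint\psi_1(1-\psi_2)g_n\leq\iint\psi_1(1-\psi_2)e_n.$$
We add the last two inequalities. Since the energy of $v_n$ is $\mu_n^{-\sigma}E$, we obtain \eqref{window}.

\emph{Step 2. Pointwise bounds.} By Lemma \ref{L:point}, for all $R>0$ and $T>0$ we have $|v_n|\leq C_R$ on $\{r\geq R,\ |t|\leq T\}$ for large $n$, with $C_R$ independent of $T$. Moreover, for every $t_0$ and large $n$,
$$|v_n|\lesssim1\quad\text{on }\{r\geq4+|t-t_0|,\ t\geq-t_n/\mu_n\}.$$
For $p=p_*$ this holds because these points are good. For $p>p_*$, apply Lemma \ref{L:ext} with $R=3$, from a time in $[t_0,t_0+1]$ at which $\|\vec v_n\|\lesssim1$. Together, these bounds give $|F_n|\lesssim r^{-3/2}$ on all the rays $(t\pm\tau,r+\tau)$, $\tau\geq0$, issued from a given compact subset of $\R\times D$.

\emph{Step 3. Passing to the limit.} Formulas \eqref{rayb} and \eqref{raya} hold for $v_n$, with
$$G_n(s)=\mu_n^{\frac{1-\sigma}2}G(t_n+\mu_ns),\qquad H_n(s)=\mu_n^{\frac{1-\sigma}2}H(t_n+\mu_ns).$$
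Both tend to $0$ in $L^2_{\rm loc}(\R)$. Thus $a_n$ and $b_n$ are locally bounded in $L^\infty_tL^2_r$, and a subsequence of $w_n$ converges locally uniformly on $\R\times D$. By Step 2, the integrals along rays converge locally uniformly too. Hence $a_n$ and $b_n$ converge locally in $L^\infty_tL^2_r$, and the limit of $w_n$ is $C^1$ and nonradiative. By Proposition \ref{P:rigidity} it is stationary. The bound on $\int_Dg\,r\,dr$ follows from \eqref{window} and Fatou's lemma.
\end{proof}

\subsection{Proof of the soliton resolution}
We now prove Theorem \ref{T:main}.

\emph{Step 1. All points with $r$ large are good.} Assume not. Given $n$, start from a bad point $(t^0,r^0)$ with $r^0\geq n$. If there is a bad point with $r\geq2r^j+|t-t^j|/n$, call it $(t^{j+1},r^{j+1})$. Then $r^j\geq2^jr^0$ and $t^j\leq t^0+nr^j$. By the first limit in \eqref{rad}, the process stops, at a bad point $(t_n,\mu_n)$ with $\mu_n\geq n$. The same limit shows that $t_n/\mu_n\to\infty$.

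Proposition \ref{P:limit} applies with $\eps_n=1/n$. By Lemma \ref{L:stat}, the limit is $0$ or, if $p=p_*$, of the form $\pm r^\nu W_\lambda$. In either case $(t_n,\mu_n)$ is good for large $n$ along the subsequence, a contradiction. So there is $R_1\geq1$ such that all points with $r\geq R_1$ are good.

\emph{Step 2. Boundedness and local convergence.} Proposition \ref{P:limit} now applies with $\mu_n=R_1$ to any sequence $t_n\to\infty$. A subsequence of $\vec u(t_n)$ therefore converges, in the energy norm on bounded sets, to a stationary solution of \eqref{NLW}. Together with \eqref{coercive} and conservation of energy, this shows that $\vec u$ is bounded in $\HHH$.

The trajectory is continuous and precompact for this metrizable local topology, so its limit set is connected. It is countable by Proposition \ref{P:stat}, hence a single point $(Q,0)$. If $p=p_*$, then $Q=0$. If $p>p_*$, we set $S(t)=r^\nu Q$ and skip the next step.

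\emph{Step 3. The bubbles.} Let $p=p_*$ and $V(t,x)=v(t,e^x)$, extended by $0$ for $x<0$. Let $t_n\to\infty$ and $y_n\in\R$. A subsequence of $V(t_n,y_n+\cdot)$ converges locally uniformly to $0$ or to a translate of $\pm\omega$. Indeed, we use Step 2 if $y_n$ is bounded above, \eqref{rad} if $e^{y_n}\gtrsim t_n$, and Proposition \ref{P:limit} with Lemma \ref{L:stat} in the remaining case. A nonzero limit can only arise in this last case, where the convergence also holds locally in the energy norm.

Let $\varphi\geq0$ be a smooth even mollifier. We take its support so small that the only critical point of $\varphi*\omega$ in $\{\varphi*\omega\geq\omega_0/4\}$ is a nondegenerate maximum at $0$, with value larger than $\frac34\omega_0$. Put $\tilde V=\varphi*_xV$, and consider the points $x$ at which $\partial_x\tilde V(t,x)=0$ and $|\tilde V(t,x)|\geq\omega_0/2$. For large $t$, the preceding paragraph shows that they all satisfy $\partial_x^2\tilde V\neq0$ and $|\tilde V|>\frac34\omega_0$. They stay in a compact set when $t$ does. By the implicit function theorem, they form finitely many continuous curves $x_1(t)<\dots<x_J(t)$, on which $\tilde V$ has constant signs $\iota_j$.

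Let $\lambda_j=e^{x_j-x_0}$ and $S(t)=\sum_j\iota_jr^\nu W_{\lambda_j(t)}$. The description of the possible limits gives $1\ll\lambda_1\ll\dots\ll\lambda_J\ll t$, and, for every $R>1$,
$$\|v(t)-S(t)\|_{L^\infty}+\sum_j\|\vec v(t)-(S(t),0)\|_{(\lambda_j/R,\,R\lambda_j)}\longrightarrow0.$$

\emph{Step 4. The remainder vanishes.} In both cases, let $\vec f=\vec v-(S,0)$ and $\mathcal R(t)=\|\vec f(t)\|^2_{(1,t/4)}$. By \eqref{rad} and Lemma \ref{L:free}, it remains to prove that $\mathcal R(t)\to0$. We also have $\int_{\eps t}^{t/2}g\,r\,dr\to0$ for every $\eps\in(0,\frac12)$.

Let $\Sigma=\|\nabla Q\|_{L^2(\Omega)}^2$ if $p>p_*$, and $\Sigma=J\|\nabla W\|_{L^2(\R^d)}^2$ if $p=p_*$. By the stationary equation, both $\|(S,0)\|^2$ and $\int r^{-\delta}|S|^{p+1}dr/r$ tend to $\Sigma$. The function $\vec f$ is bounded in norm, and tends to $0$ at each scale at which $S$ is concentrated. Hence
$$\|\vec v\|_{(1,t/4)}^2=\Sigma+\mathcal R+o(1),\qquad\int_1^\infty qv^2\,\frac{dr}r=\Sigma+o(1).$$
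For the second relation we use $q\lesssim r^{-\delta}$ if $p>p_*$, and $\|f\|_{L^\infty}\to0$ if $p=p_*$. The region $r\geq t/4$ contributes $o(1)$ to that integral. Therefore
\begin{gather}
E=\Big(\frac12-\frac1{p+1}\Big)\Sigma+\frac12\|\vec v_L\|^2+\frac12\mathcal R(t)+o(1),\label{energy}\\
\mathcal R(t)=\int\chi(r/t)\,(2v_t^2-\LLL)\,r\,dr+o(1).\label{Nehari}
\end{gather}
By \eqref{energy}, $\mathcal R$ has a limit. It is enough to show that the mean of \eqref{Nehari} over $[T,2T]$ tends to $0$. For $R\geq8$, the quantities
$$\mathcal M=\int\chi(r/t)\,vv_t\,r\,dr,\qquad\mathcal V=\int\chi(r/t)\big(1-\chi(r/R)\big)r^2v_tv_r\,dr$$
are $o(t)$. By \eqref{idL}, $\mathcal M'=\int\chi(r/t)\LLL\,r\,dr+o(1)$. By \eqref{idP} and Step 2,
$$\mathcal V'=-\int\chi(r/t)\,v_t^2\,r\,dr+O\Big(\|(r^\nu Q,0)\|^2_{(R/4,R/2)}+\delta R^{-\delta}\Big)+o(1).$$
Integrate over $[T,2T]$, divide by $T$, and let $T\to\infty$, then $R\to\infty$. We obtain $\mathcal R\to0$, and the proof is complete. \qed

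\section{Complements on the dynamics}\label{S:further}

\subsection{Global solutions that do not scatter}
We prove Corollary \ref{C:threshold}.

\emph{The set of global data is closed.} Along a convergent sequence of global data, the constant in Lemma \ref{L:Levine} can be taken uniform. The limit solution thus satisfies $|v|\leq C(1+t/r)$ on its interval of existence, and so it is global.

\emph{The set of scattering data is open.} Let $u$ scatter. Then $E=\frac14\|G\|_{L^2}^2$ and $\|v(t)\|_{L^\infty}\to0$. Define $\eps_1$ by $\eps_1^{p-1}=\nu^2/2$, and let $\eta_1>0$ be small. Choose $A$, and then $T$ large, so that
$$\frac14\int_{|r-T|\leq A}b(T,r)^2\,dr>E-\eta_1,\qquad\|v(T)\|_{L^\infty}<\frac{\eps_1}2.$$
These inequalities also hold for every solution with nearby data. Consider such a solution, for $t\geq T$ and as long as $|v|\leq\eps_1$. Then $e\approx g$, the function $b$ varies by $O(T^{-1/2})$ along each outgoing ray in the strip $|r-t|\leq A$, and
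$$re\geq\tfrac14\big(b+\tfrac12r^{-1/2}v\big)^2.$$
So the strip carries energy at least $E-2\eta_1$, provided $T$ was chosen large enough. By \eqref{Sob}, $|v|\lesssim\sqrt{\eta_1}$ outside the strip. By the Cauchy--Schwarz inequality, $|v|\lesssim\sqrt{\eta_1}+\sqrt{AE/T}$ inside it. Thus $|v|\leq\eps_1/2$. By continuity, the solution is global and $q\leq\nu^2/2$ for $t\geq T$. Since nonzero stationary solutions and ground states reach $q\geq\nu^2$, Theorem \ref{T:main} shows that it scatters.

Let $\alpha$ be the supremum of the $\alpha'$ such that the data $s(u_0,u_1)$ scatter for all $0\leq s<\alpha'$. It is positive by openness. It is finite because large multiples have negative energy, while global solutions have $E\geq0$ by \eqref{energy}. The data $\alpha(u_0,u_1)$ are global by closedness, and do not scatter by openness. \qed

\subsection{The rate of convergence}
We prove Theorem \ref{T:rate}. Let the data be supported in $\{r\leq R\}$. Put $f(s)=|s|^{p-1}s$, $P=rQ$ and $z=w-P$. Here $w=ru$ and $F=r^{1-p}f(w)$. Thus $z_{tt}-z_{rr}=Vz$, where $|V|\lesssim r^{1-p}(1+|w|)^{p-1}$, and $V(t,r)\to V_0(r)=p|Q|^{p-1}$ locally uniformly as $t\to\infty$. By the energy bound and finite speed of propagation,
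\begin{equation}\label{wbound}
|w(t,r)|\lesssim\min\big(r,(R+t-r)_+\big)^{1/2}.
\end{equation}
In particular $|V|\lesssim r^{(1-p)/2}$.

\emph{Step 1. An equation on the boundary.} Let $Y(t)=z_r(t,1)$, and set $w=0$ for negative times. By \eqref{raya} and the equation for $P$, for $t\geq R$,
\begin{equation}\label{Yeq}
Y(t)=\int_1^\infty r^{1-p}\big[f(w(t+1-r,r))-f(P(r))\big]dr.
\end{equation}
By dominated convergence, $Y$ is continuous and tends to $0$. For $t-r\geq R$, d'Alembert's formula with the roles of $t$ and $r$ exchanged reads
\begin{equation}\label{side}
z(t,r)=\frac12\int_{t-r+1}^{t+r-1}Y-\frac12\int_1^r\!\int_{|t'-t|\leq r-r'}Vz\,dt'dr'.
\end{equation}
Fix $(t,r)$, and let $I=\int_{t-r+1}^{t+r-1}|Y|$ and $N(r')=\frac1{r'}\int_{|t'-t|\leq r-r'}|z(t',r')|\,dt'$. Formula \eqref{side} gives $N(r')\leq I+C\int_1^{r'}s^{(3-p)/2}N(s)\,ds$. Since $p>5$, Gr\"onwall's lemma yields $N\lesssim I$, and then
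\begin{equation}\label{zbound}
|z(t,r)|\lesssim\int_{t-r+1}^{t+r-1}|Y|.
\end{equation}

\emph{Step 2. The linearized equation.} For a bounded continuous function $Y_\infty$ on $\R$, let $z_\infty$ solve \eqref{side} with $(Y,V)$ replaced by $(Y_\infty,V_0)$. It also satisfies \eqref{zbound}. The operator
$$\mathcal KY_\infty(t)=\int_1^\infty V_0(r)\,z_\infty(t+1-r,r)\,dr$$
commutes with translations. It is dominated by the convolution with $C\int_{1+s/2}^\infty V_0$, $s>0$, which is an integrable function of $s$. So $\mathcal K$ is the convolution with some $k\in L^1(\R)$.

For $\xi\in\R$ let $\varphi_\xi''+(\xi^2+V_0)\varphi_\xi=0$, with $\varphi_\xi(1)=0$ and $\varphi_\xi'(1)=1$. Taking $Y_\infty=e^{i\xi t}$, we find
$$1-\hat k(\xi)=1-\int_1^\infty V_0\varphi_\xi e^{-i\xi(r-1)}dr=\lim_{r\to\infty}e^{-i\xi(r-1)}\big(\varphi_\xi'+i\xi\varphi_\xi\big).$$
For $\xi\neq0$ this is nonzero, because $V_0\in L^1$ implies that $\varphi_\xi'^2+\xi^2\varphi_\xi^2$ has a positive limit.

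For $\xi=0$ we use, as in \cite{DY24}, the solution $\zeta=rP'-\frac{p-3}{p-1}P$ of $\zeta''+V_0\zeta=0$ generated by scaling. It has a finite limit, and $\zeta'=O(r^{2-p})$. Constancy of the Wronskian gives $\varphi_0'(\infty)\zeta(\infty)=P'(1)\neq0$. Thus $1-\hat k(0)=\varphi_0'(\infty)\neq0$, and $\Phi=\varphi_0/(r\varphi_0'(\infty))$ is well defined.

By Wiener's lemma, $1-\mathcal K$ is invertible on bounded continuous functions. Hence, for a constant $c$, the only bounded solution of $Y_\infty=\mathcal KY_\infty+c$ is $Y_\infty=c/\varphi_0'(\infty)$. For this solution, $z_\infty=c\,r\Phi$.

\emph{Step 3. Limits.} Let $t_n\to\infty$ and $\eps_n>0$ satisfy
\begin{equation}\label{Ypeak}
|Y(t)|\lesssim\eps_n\max\big(1,(t_n/t)^{p-2}\big)\quad(t\geq R),\qquad t_n^{2-p}/\eps_n\to\theta\in[0,\infty).
\end{equation}
We claim that $z(t_n+\cdot,\cdot)/\eps_n\to\theta c_0\,r\Phi$ locally in $C^1$, where $c_0=-\frac{2^{p-2}}{p-2}f(\ell)$.

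By \eqref{side} and \eqref{zbound}, this sequence is locally bounded in $C^1$, so a subsequence converges locally uniformly to some $z_\infty$. In \eqref{Yeq} take $t=t_n+O(1)$, put $s=t+1-2r$, and split the integral into four parts.
\begin{itemize}
\item If $r\leq t/4$, the integrand $Vz$ is $O(\eps_nr^{(3-p)/2})$ by \eqref{zbound}. Dominated convergence applies after division by $\eps_n$.
\item If $r\geq t/4$ and $s\geq R$, then $|V|\lesssim t^{1-p}s^{(p-1)/2}$ by \eqref{wbound}, and $|z|\lesssim\eps_nt^{p-2}s^{3-p}$ by \eqref{zbound}. This part is $O\big(\eps_nt^{-1}\int_R^ts^{(5-p)/2}ds\big)=o(\eps_n)$.
\item The part $|s|\leq R$ is $O(t^{1-p})=o(\eps_n)$.
\item If $s\leq-R$, then $w=0$. This part equals
$$-\int_{(t+1+R)/2}^\infty r^{1-p}f(P)\,dr=(c_0+o(1))\,t^{2-p}.$$
\end{itemize}
Therefore $Y(t_n+\cdot)/\eps_n$ converges locally uniformly to a bounded function $Y_\infty$. By \eqref{side}, $z_\infty$ is associated with $Y_\infty$ as in Step 2, and the convergence holds locally in $C^1$. Moreover $Y_\infty=\mathcal KY_\infty+\theta c_0$, and Step 2 proves the claim.

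\emph{Step 4. Conclusion.} Suppose that $t^{p-2}|Y(t)|$ is unbounded. Let $t_n$ maximize $|Y(t)|\min(1,(t/n)^{p-2})$ over $t\geq R$. As in the proof of \eqref{peak}, condition \eqref{Ypeak} holds with $\eps_n=|Y(t_n)|$ and $\theta=0$. Step 3 gives $Y(t_n)/\eps_n\to0$, which is absurd.

Hence $|Y(t)|\lesssim t^{2-p}$. Step 3 now applies to every sequence $t_n\to\infty$, with $\eps_n=t_n^{2-p}$ and $\theta=1$. Since $u-Q=z/r$, this is the statement of Theorem \ref{T:rate}. \qed

\end{document}
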